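\documentclass{article}
\usepackage{amsthm,amssymb,amsmath,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{Four-coloring randomly perturbed graphs on surfaces. A linear-time algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a linear-time algorithm for $4$-colorability of graphs embedded in a fixed surface. It is correct with probability arbitrarily close to one on every graph from which an arbitrarily small random fraction of the vertices has been deleted. A bounded number of vertices may be precolored. The algorithm is based on a local-to-global theorem: if all small subgraphs of an embedded graph are $4$-colorable, then the graph has many disjoint vertex sets, of size bounded in terms of the genus alone, such that deleting any one of them leaves a $4$-colorable graph.
\end{abstract}

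\section{Introduction}

The complexity of $k$-coloring graphs on a fixed surface is known for every $k$ other than four. For $k\ge 5$, a surface admits only finitely many minimal non-$k$-colorable graphs; the hardest case $k=5$ is due to Thomassen~\cite{thomassen}. One can look for all of them in linear time by a result of Eppstein~\cite{eppstein}. For $k=3$, the problem is NP-complete already in the plane~\cite{gjs}, and Dvo\v{r}\'ak, Kr\'al' and Thomas~\cite{dkt} proved that it can be solved in linear time on every surface once triangles are forbidden.

For $k=4$, the Four Color Theorem~\cite{ah,rsst} makes the problem trivial on the sphere. On any other surface, neither a polynomial-time algorithm nor a hardness result is known, and even graphs drawn in the plane with one crossing are not understood~\cite{dlm}. The approach used for five colors breaks down, since Fisk~\cite{fisk} found triangulations that fail to be $4$-colorable for a global parity reason, although all their small subgraphs are planar.

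We do not determine the worst-case complexity. We show that the problem can be solved in linear time in the setting of smoothed analysis~\cite{st}, where an arbitrary input undergoes a slight random perturbation. Let $G$ be a graph, possibly with some precolored vertices. For $0\le p\le 1$, let $G_p$ be obtained from $G$ by deleting each vertex that is not precolored independently with probability $p$. A \emph{$\rho$-perturbation} of $G$ is the graph $G_p$ for $p$ chosen uniformly from $[0,\rho]$. Our main result is as follows.

\begin{theorem}\label{thm-alg}
For every surface $\Sigma$, integer $k$ and real numbers $\rho,\varepsilon\in(0,1)$, there exists a deterministic linear-time algorithm with input
\begin{itemize}
\item $G$: a graph embedded in $\Sigma$, and
\item $\psi$: an assignment of colors from $\{1,2,3,4\}$ to at most $k$ vertices of $G$,
\end{itemize}
which either returns a subgraph of bounded size that has no $4$-coloring agreeing with $\psi$, or reports that $\psi$ extends to a $4$-coloring of $G$. If the algorithm is run on a $\rho$-perturbation of an arbitrary such input, then its answer is correct for the perturbed input with probability at least $1-\varepsilon$.
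\end{theorem}

The algorithm is the same as the one for five colors: it searches for a small obstruction. It succeeds because the finiteness theorem of Thomassen remains true for four colors, as long as we only ask about graphs whose non-colorability can survive a perturbation.

\begin{theorem}\label{thm-robust}
For every surface $\Sigma$ and real numbers $p,\varepsilon\in(0,1)$, there exists an integer $t$ such that the following holds. If $G$ is embedded in $\Sigma$ and $G_p$ fails to be $4$-colorable with probability at least $\varepsilon$, then $G$ has a non-$4$-colorable subgraph with at most $t$ vertices.
\end{theorem}

Both results follow from a statement that involves no randomness.

\begin{theorem}\label{thm-main}
For every $g\ge 0$ there exists an integer $q=q(g)$, and for every $s\ge 0$ there exists an integer $t=t(g,s)$, with the following property. Let $G$ be a graph embedded in a surface of Euler genus at most $g$, such that every subgraph of $G$ with at most $t$ vertices is $4$-colorable. Then for every set $S\subseteq V(G)$ of size at most $s$, there exists a set $X\subseteq V(G)\setminus S$ of size at most $q$ such that $G-X$ is $4$-colorable.
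\end{theorem}

The examples of Fisk show that $X$ is needed, and the assumption on small subgraphs is needed since $S$ could contain one that is not $4$-colorable.

The closest earlier question is that of Albertson~\cite{albertson}, who asked whether every graph on a fixed surface becomes $4$-colorable after deleting a bounded number of vertices; see~\cite{kt} for the analogue for $3$-coloring triangle-free graphs. A positive answer follows easily from the case $S=\emptyset$, but such a bound alone is of no use here, as a perturbation is unlikely to remove one particular set. What matters in Theorem~\ref{thm-main} is that $q$ does not depend on $s$, and that the only obstacle to moving $X$ away from $S$ is an actual small subgraph of $G$.

Our main tool is the recent theorem of Inoue, Kawarabayashi, Miyashita, Mohar, Thomassen and Thorup~\cite{nearlinear} on linearly many D-reducible configurations, which extends the work of Steinberger~\cite{steinberger}. We dismantle the graph by removing reducible parts until its size is bounded, color what is left, and put the parts back using Kempe changes. On a surface, a part may be impossible to put back, because its Kempe chains cross. We show that this happens only a bounded number of times in the whole process. The main difficulty is that reducible parts are only guaranteed to exist after diagonals are added to the $4$-faces, and these new edges could make the final graph non-colorable. We first prepare the graph so that every choice of the diagonals allows us to dismantle it, and then choose the diagonals according to a coloring of a bounded subgraph.

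Let us note that the proof relies on three computer-assisted results, namely the Four Color Theorem and Theorems~\ref{thm-linear} and~\ref{thm-proj} below, but it needs no new computation. The algorithm does not output a coloring. We leave open whether a coloring can be found efficiently, and whether Theorem~\ref{thm-alg} holds for each fixed $p>0$ rather than for a random one.

Section~\ref{sec-defs} collects the definitions and the results that we use. In Section~\ref{sec-patches}, we introduce patches, the parts to be removed, and bound the number of failures. In Section~\ref{sec-find}, we show how to find patches. Theorem~\ref{thm-main} is proved in Section~\ref{sec-small}, and the other two theorems in Section~\ref{sec-alg}.

\section{Definitions and previous results}\label{sec-defs}

Surfaces are compact, connected and without boundary. Graphs have no loops. We can assume that the graphs in Theorems~\ref{thm-alg}--\ref{thm-main} are simple, but auxiliary graphs may have parallel edges, and two parallel edges form a cycle. From now on, a \emph{coloring} is a proper coloring by four colors, and a graph is \emph{colorable} if it has one.

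A cycle is \emph{contractible} if it bounds a disk. In the plane and in every surface other than the sphere, this disk is unique, and its interior is the \emph{inside} of the cycle. An \emph{$\ell$-face} is a face homeomorphic to an open disk whose boundary walk has length $\ell$. A simple graph in a surface other than the sphere has no $2$-faces, and each of its $4$-faces is bounded by a cycle. A \emph{diagonal} of such a face is a new edge drawn in it between two opposite vertices.

We use the following standard facts about a surface $\Sigma$ of Euler genus $g$; see~\cite{mt} for background.
\begin{itemize}
\item By Euler's formula, at least $|E(G)|-|V(G)|+2-g$ faces of a non-empty graph $G$ embedded in $\Sigma$ are open disks. In particular, $K_{3,n}$ does not embed in $\Sigma$ for $n>2g+2$.
\item The Euler genus of a graph is additive over its components and blocks.
\item A connected graph whose cycles are all contractible is contained in a disk.
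\item The intersection number of closed curves modulo $2$ is a bilinear form on the $g$-dimensional space $H_1(\Sigma;\mathbf{Z}_2)$.
\end{itemize}

A \emph{piece} is a graph $F$ drawn in a closed disk. Its vertices on the boundary of the disk are \emph{terminals}, and the others are \emph{inner}. An edge between two terminals is a \emph{link}. We require that links join cyclically consecutive terminals, and that the other edges meet the boundary only in their ends. A \emph{state} is a coloring of the subgraph induced by the terminals.

A \emph{pairing} is one of the three partitions of the colors into two pairs. For a state $\psi$ and a pairing $\pi$, a \emph{$\pi$-partition} is a partition of the terminals into blocks such that
\begin{itemize}
\item each block is colored from a single pair of $\pi$,
\item the ends of a link belong to the same block whenever they are colored from the same pair, and
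\item no two blocks \emph{cross}, that is, there are no four terminals that in their cyclic order alternate between two blocks.
\end{itemize}
To \emph{switch} a block means to exchange the two colors of its pair on it. A \emph{switch} of a $\pi$-partition is a state obtained from $\psi$ by switching some of the blocks, possibly none. A set $\Psi$ of states is \emph{consistent} if for every $\psi\in\Psi$ and every pairing $\pi$, there exists a $\pi$-partition all of whose switches belong to $\Psi$. Note that a consistent set is closed under permutations of colors. The piece $F$ is \emph{reducible} if every non-empty consistent set contains a state that extends to a coloring of $F$.

Let $H$ be a graph embedded in $\Sigma$. We say that $F$ \emph{occurs} in $H$ with \emph{interior} $K\subseteq V(H)$ if there exists a continuous map from the closed disk to $\Sigma$, injective on the open disk, that takes
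\begin{itemize}
\item the inner vertices bijectively to $K$, and the edges incident with them bijectively to the edges of $H$ incident with $K$, and
\item the terminals to vertices of $H-K$, so that the ends of each link are taken to adjacent vertices.
\end{itemize}
Distinct terminals may have the same image, and other parts of $H$ may meet the image of the disk.

A cycle in a triangulation of the sphere is \emph{obstructing} if it has length at most four and a vertex on each side, or length five and at least two vertices on each side. The following is the main structural result of~\cite{nearlinear}; see also~\cite[Theorem~3]{linear}.

\begin{theorem}[Inoue et al.~\cite{nearlinear}]\label{thm-linear}
There exists $\delta\in(0,1)$ such that every simple triangulation of the sphere with $n$ vertices contains either $\lfloor\delta n\rfloor$ pairwise vertex-disjoint induced D-reducible configurations of ring size at most $18$, or $\lfloor\delta n\rfloor$ pairwise vertex-disjoint obstructing cycles.
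\end{theorem}

We only need three well-known properties of such a configuration. It is connected, it is not a single vertex of degree at least five, and its vertex set is the interior of an occurrence of a reducible piece with at most $18$ terminals. This piece is the free completion of the configuration, with the edges of the ring as links.

In~\cite{nearlinear}, D-reducibility is phrased in terms of Kempe changes in arbitrary plane graphs attached to the ring. This implies reducibility in our sense. Indeed, consider a state in a consistent set $\Psi$ together with its three partitions. Outside of the ring, connect each block by a tree, so that the trees for the same pairing are disjoint. Turn each crossing into a vertex with the color shared by the two pairs involved, and subdivide edges so that each tree is properly colored by its pair. In the resulting plane graph, every Kempe change leads to a state of $\Psi$.

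We also need the classification of projective-planar snarks.

\begin{theorem}[Inoue et al.~\cite{projective}]\label{thm-proj}
Every cyclically $4$-edge-connected cubic graph embeddable in the projective plane, other than the Petersen graph, is $3$-edge-colorable.
\end{theorem}

Finally, applying the separator theorem~\cite{ast} recursively as in~\cite{lt} gives the following.

\begin{theorem}\label{thm-sep}
For every $g\ge 0$ and $\alpha>0$, there exists an integer $M$ such that every graph $H$ of Euler genus at most $g$ has a set of at most $\alpha|V(H)|$ vertices whose deletion leaves only components with at most $M$ vertices.
\end{theorem}

\section{Patches}\label{sec-patches}

We start with pieces that have few terminals. The first lemma is essentially due to Birkhoff~\cite{birkhoff}.

\begin{lemma}\label{lemma-four}
Let $F$ be a piece without links. If $F$ has at most three terminals, then every state extends to a coloring of $F$. If $F$ has at most four terminals, then it is reducible.
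\end{lemma}
\begin{proof}
Given a state, identify consecutive terminals of the same color and join consecutive terminals of different colors by edges. The resulting graph is planar and loopless, and thus colorable. If at most three terminals remain, then they are pairwise adjacent, and after permuting the colors we obtain an extension of the state. This proves the first claim.

Suppose that $F$ has terminals $x_1,\ldots,x_4$ and that no state of a non-empty consistent set $\Psi$ extends. By the previous paragraph, every state of $\Psi$ is a coloring of the cycle $x_1x_2x_3x_4$. Choose a state of $\Psi$ and a pairing such that $x_1,x_3$ are colored from one pair and $x_2,x_4$ from the other. Since blocks do not cross, we can by symmetry assume that $\{x_1\}$ is a block of the corresponding partition. Switching it changes whether $x_1$ and $x_3$ have the same color. Hence, $\Psi$ contains either all colorings of the cycle in which $x_2$ and $x_4$ have the same color, or all in which they do not. Add the cycle to $F$, and outside of the disk identify $x_2$ with $x_4$ in the former case and join them in the latter. By the Four Color Theorem, a state of $\Psi$ extends, a contradiction.
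\end{proof}

For five terminals, the analysis of Birkhoff leaves one exceptional consistent set, which is known to correspond to the Petersen graph; see e.g.~\cite{cones}. Theorem~\ref{thm-proj} allows us to dispose of it.

\begin{lemma}\label{lemma-five}
Let $F$ be a piece with five terminals whose links form a $5$-cycle $R$. If no inner vertex is adjacent to all five terminals, then $F$ is reducible.
\end{lemma}
\begin{proof}
Adding inner vertices only makes it harder to extend a state. We can thus remove parallel edges and then triangulate the disk, adding only edges incident with new vertices and making each new vertex adjacent to at most two terminals. By Lemma~\ref{lemma-four}, we can then delete all vertices inside triangles. Hence, we can assume that $F$ is a simple triangulation of the disk in which every triangle bounds a face. The cycle $R$ is induced and no vertex is adjacent to all of it, and so $F$ has at least two inner vertices.

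Index the links by $\mathbf{Z}_5$ in order, identify the colors with the elements of $\mathbf{Z}_2^2$, and let the \emph{value} of an edge be the sum of the colors of its ends. In a state, the values of the links are non-zero and sum to zero. Thus, one value appears three times and the other two appear once. The \emph{type} of the state is the pair of links whose values appear once; it determines the state up to a permutation of colors. The states that use three colors are exactly those of the \emph{consecutive} types $\{i,i+1\}$. By applying the Four Color Theorem after a modification outside of the disk, we see that each of the following sets contains a type whose states extend to $F$.
\begin{enumerate}[(a)]
\item The set of consecutive types. Add a vertex adjacent to all terminals.
\item $\{\{1,2\},\{1,3\},\{2,3\}\}$. Identify the ends of the path formed by the links $4$ and $0$, forcing these links to have the same value.
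\item $\{\{0,2\},\{0,3\},\{1,2\},\{1,3\}\}$. Add two edges that form triangles with the links $0,1$ and with the links $2,3$.
\end{enumerate}

Suppose that no state of a non-empty consistent set $\Psi$ extends, and view $\Psi$ as a set of types. We claim that
\begin{itemize}
\item[$(*)$] if $\{i,j\}\in\Psi$, then $\{i,j'\}\in\Psi$ for one of the two neighbors $j'$ of $j$ in the cyclic order on $\mathbf{Z}_5\setminus\{i\}$.
\end{itemize}
Indeed, take the pairing in which the ends of the link $i$ are colored from the same pair. The other four links split $R$ into four paths, colored alternately from the two pairs. Since blocks do not cross, some two opposite paths are blocks by themselves. One of them lies between $j$ and a neighbor $j'$, and switching it gives the type $\{i,j'\}$.

Suppose that $\Psi$ contains a consecutive type. By (a) and symmetry, we can assume that $\{1,2\}\in\Psi$ and $\{0,1\}\notin\Psi$. By $(*)$ with $(i,j)=(1,2)$, we have $\{1,3\}\in\Psi$, and so $\{2,3\}\notin\Psi$ by (b). Now $(*)$ with $(i,j)=(2,1)$ and $(i,j)=(3,1)$ gives $\{0,2\},\{0,3\}\in\Psi$, contradicting (c). Therefore, $\Psi$ contains only the types $\{i,i+2\}$, and by $(*)$ it contains all five of them.

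Let $R=x_0x_1x_2x_3x_4$. The five triangles $x_ix_{i+1}x_{i+3}$ form a M\"obius band bounded by $R$. Gluing it to $F$ gives a simple triangulation of the projective plane; let $D$ be its dual. An edge cut of $D$ corresponds to a sum of face boundaries modulo $2$, which is a subgraph with even degrees containing an even number of chords of $R$. If the cut has size at most three, then this subgraph is a triangle with zero or two chords, and thus it bounds a face. Hence, $D$ is cyclically $4$-edge-connected. It has at least $12$ vertices, and so it is $3$-edge-colorable by Theorem~\ref{thm-proj}.

Use the non-zero elements of $\mathbf{Z}_2^2$ as the edge colors. They sum to zero around each face, and so on $F$ they are the values of a coloring. The faces of the M\"obius band form a $5$-cycle in $D$, whose edges are colored $a,b,a,b,c$ in order. The edges leaving this cycle, which are dual to the links, therefore have colors $c,c,c,a,b$. Adjacent faces of the band contain non-consecutive links. Thus, the coloring of $F$ extends a state of a type $\{i,i+2\}$, a contradiction.
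\end{proof}

A \emph{patch} in an embedded graph $H$ is a non-empty set $K\subseteq V(H)$ such that $H[K]$ is connected and $K$ is the interior of an occurrence of a reducible piece with at most $18$ terminals, each of which has an inner neighbor. The size of a patch is not bounded. A patch clearly remains a patch when we add vertices and edges not incident with it. It also survives deletions.

\begin{lemma}\label{lemma-sub}
Suppose that a reducible piece $F$ with at most $18$ terminals occurs in $H$ with interior $K$, and let $X\subseteq V(H)$. Then the vertex set of every component of $H[K\setminus X]$ is a patch in $H-X$.
\end{lemma}
\begin{proof}
Let $F'$ be the subgraph of $F$ induced by the component and by those terminals that have a neighbor in it and are not mapped to $X$. We need to show that $F'$ is reducible. Let $\Psi'$ be a non-empty consistent set of states of $F'$, and let $\Psi$ consist of the states of $F$ whose restriction belongs to $\Psi'$. Each terminal is linked to at most two others, and thus $\Psi\neq\emptyset$.

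Given a state of $\Psi$ and a pairing $\pi$, take the $\pi$-partition for its restriction given by the consistency of $\Psi'$, and add the remaining terminals as one-element blocks. For each link whose ends are colored from the same pair, merge the blocks containing its ends. Merging blocks that contain consecutive terminals creates no crossing. We obtain a $\pi$-partition all of whose switches belong to $\Psi$. Hence, $\Psi$ is consistent, one of its states extends to $F$, and its restriction extends to $F'$.
\end{proof}

On a surface, a single patch need not be reducible in any useful sense, but one of many is. The use of random Kempe changes to make progress on many configurations at once is taken from~\cite{nearlinear}.

\begin{lemma}\label{lemma-many}
For every $g$, there exists an integer $N=N(g)$ as follows. Let $H$ be a graph embedded in a surface of Euler genus $g$, let $K_1,\ldots,K_N$ be disjoint patches with no edges between them, and let $A$ be the set of the remaining vertices. If $H[A]$ is colorable, then $H[A\cup K_i]$ is colorable for some $i$.
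\end{lemma}
\begin{proof}
Let $F_i$ be a piece showing that $K_i$ is a patch. A state of $F_i$ is \emph{$0$-good} if it extends to $F_i$. It is \emph{$(j+1)$-good} if there exists a pairing $\pi$ such that every $\pi$-partition has a $j$-good switch. The sets of $j$-good states increase with $j$, and the states that are not $j$-good for any $j$ form a consistent set. Since $F_i$ is reducible, every state is $L$-good for $L=4^{18}$.

Consider a coloring $\varphi$ of $H[A]$ and a pairing $\pi$. A \emph{chain} is a component of the subgraph of $H[A]$ induced by the vertices colored from one pair of $\pi$. The coloring gives a state of each $F_i$, and the chains partition its terminals. This is a $\pi$-partition unless two of its blocks cross, in which case we say that $K_i$ is \emph{crossed}.

We claim that at most $4g$ patches are crossed. For each crossed patch $K_i$, choose distinct chains $P_i$ and $Q_i$ between which four of its terminals alternate. Declare each chain red or blue at random. For some outcome, the set $I$ of indices such that $P_i$ is red and $Q_i$ is blue accounts for at least a quarter of the crossed patches. For $i\in I$, join the two chosen terminals of $P_i$ by a path through the inner vertices of $F_i$, and close it up by a path in $P_i$ to a closed curve $\alpha_i$. Define $\beta_i$ in the same way using $Q_i$. For distinct $i,j\in I$, the curves $\alpha_i$ and $\beta_j$ are disjoint. The curves $\alpha_i$ and $\beta_i$ meet only in $H[K_i]$, where they follow two arcs of a disk with alternating ends, and so their intersection number is odd. Hence, the homology classes of the curves $\alpha_i$ are linearly independent over $\mathbf{Z}_2$, and $|I|\le g$. The claim follows.

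Let $n_0=1$, $n_{j+1}=3\cdot 2^{18}n_j+12g$ and $N=n_L$. Suppose that a coloring of $H[A]$ gives $(j+1)$-good states to $n_{j+1}$ patches. At most $12g$ of them are crossed for some pairing. Thus, at least $2^{18}n_j$ of them are not crossed and are $(j+1)$-good by virtue of the same pairing $\pi$. Exchange the two colors on each chain for $\pi$ independently with probability $1/2$. Each of these patches receives a $j$-good state with probability at least $2^{-18}$, and so some coloring of $H[A]$ gives $j$-good states to $n_j$ patches. Any coloring gives $L$-good states to all $n_L$ patches. By descending induction, some coloring gives a $0$-good state to one of them.
\end{proof}

Let $S$ be a set of vertices. A set $K\subseteq V(H)$ is \emph{$(r,S)$-cheap} if there exists a set $Y\subseteq V(H)\setminus S$ of size at most $r$ such that every vertex of $K\setminus Y$ lies inside a contractible cycle that has at most three vertices not in $Y$. Note that $K$ may intersect $S$. We say that $G$ \emph{$(r,S)$-reduces} to $H$ if $H$ is obtained from $G$ by repeatedly deleting an $(r,S)$-cheap patch of the current graph. The key property of this notion is that its cost does not depend on the number of steps.

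\begin{lemma}\label{lemma-peel}
Let $G$ be a graph embedded in a surface of Euler genus $g\ge1$, and suppose that $G$ $(r,S)$-reduces to $H$. If $X\subseteq V(H)$ and $H-X$ is colorable, then there exists a set $X'\subseteq V(G)\setminus S$ of size at most $rN(g)$ such that $G-X-X'$ is colorable.
\end{lemma}
\begin{proof}
Let $K_1,\ldots,K_m$ be the deleted patches in the reverse order of deletion. Let $A_0=V(H)\setminus X$. For $i=1,\ldots,m$, let $A_i=A_{i-1}\cup K_i$ if this set induces a colorable subgraph of $G$. Otherwise, let $A_i=A_{i-1}$ and say that $K_i$ \emph{fails}. By Lemma~\ref{lemma-sub}, $K_i$ is a patch in $G[A_{i-1}\cup K_i]$.

Let $G'$ be the union of $G[A_m]$ and of the graphs $G[A_{i-1}\cup K_i]$ over all failing patches $K_i$. Thus, each failing patch is kept, but its edges to all later patches are omitted. The failing patches are therefore patches in $G'$ with no edges between them, and the rest of $G'$ is the colorable graph $G[A_m]$. For a failing patch $K_i$, the graph $G'[A_m\cup K_i]$ contains $G[A_{i-1}\cup K_i]$, and so it is not colorable. By Lemma~\ref{lemma-many}, fewer than $N(g)$ patches fail.

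Let $X'$ be the union of the sets $Y$ showing that the failing patches are cheap. There exist contractible cycles $C_1,\ldots,C_h$, each with at most three vertices not in $X'$, such that every vertex of a failing patch belongs to $X'$ or lies inside one of them. For $0\le j\le h$, let $G_j$ be obtained from $G-X-X'$ by deleting the vertices inside $C_{j+1},\ldots,C_h$. Then $G_0$ is a subgraph of $G[A_m]$, and so it is colorable. The vertices of $G_j$ not in $G_{j-1}$ form the interior of a piece with at most three terminals, and so every coloring of $G_{j-1}$ extends to $G_j$ by Lemma~\ref{lemma-four}. Hence, $G_h=G-X-X'$ is colorable.
\end{proof}

\section{Finding patches}\label{sec-find}

Let us show that a large graph with few $4$-faces contains a cheap patch. The use of separators to pass to a planar part with a relatively short boundary is in the spirit of Postle and Thomas~\cite{pt} and of~\cite[Section~5]{dkt}.

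\begin{lemma}\label{lemma-find}
For every $g\ge 1$, there exists an integer $r=r(g)$ as follows. Let $H$ be a graph embedded in a surface of Euler genus $g$, let $B\subseteq V(H)$, and let $f$ be the number of $4$-faces of $H$. Suppose that every cycle in $H-B$ of length at most $r$ is contractible and that $|V(H)|>r(|B|+f+1)$. Then there exist a set $Y\subseteq V(H)\setminus B$ of size at most $r$ and a patch in $H$, each of whose vertices belongs to $Y$ or lies inside a cycle of $H[Y]$.
\end{lemma}
\begin{proof}
Let $c=6/\delta$ for the constant $\delta$ of Theorem~\ref{thm-linear}, let $M$ be given by Theorem~\ref{thm-sep} for $\alpha=1/(10c)$, and let $r=\max(M,\lceil 20c(g+1)\rceil)$. Parallel edges that bound a $2$-face can be treated as a single edge, and so we can assume that $H$ has no $2$-faces. Let $n=|V(H)|$. Choose $T\supseteq B$ of size at most $|B|+\alpha n$ such that each component of $H-T$ has at most $M$ vertices.

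Each component $C$ of $H-T$ has only contractible cycles, and thus it is contained in a disk. Let $\widehat C$ be the union of $C$ with the insides of its cycles. Any two of these sets are disjoint or nested. Let $\widehat C_1,\ldots,\widehat C_k$ be the maximal ones, and let $K_i$ be the set of vertices of $H$ in $\widehat C_i$. All other vertices belong to $T$, every edge with both ends in $K_i$ is drawn in $\widehat C_i$, and no edge joins two different sets $K_i$. If some $K_i$ contains a patch, then the conclusion holds with $Y=V(C_i)$. Suppose that this is not the case. By Lemmas~\ref{lemma-four} and~\ref{lemma-sub},
\begin{itemize}
\item[$(\dagger)$] no non-empty subset of any $K_i$ is the interior of an occurrence of a piece with at most four terminals.
\end{itemize}

Contract each $\widehat C_i$ to a vertex and delete the edges not incident with these $k$ vertices. This gives a bipartite graph embedded in the same surface. As long as it has a $2$-face, merge the two edges that bound it. In this way, the edges of $H$ leaving $K_i$ are grouped into $m_i$ bundles. The edges of a bundle have a common end outside of $K_i$, and nothing is drawn between consecutive ones. A thin neighborhood of $\widehat C_i$ and of its bundles gives a piece $F_i$ with $m_i$ terminals and no links. It occurs in $H$ with interior $K_i$, and its open disk meets no other part of $H$.

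By $(\dagger)$, we have $m_i\ge5$. Euler's formula for the bipartite graph gives $\sum_i m_i\le 2(k+|T|)+2g$, and thus $\sum_i m_i\le 4(|T|+g)$. Let $f_i$ be the number of bounded $4$-faces of the plane graph $F_i$. These are faces of $H$, and so $\sum_i f_i\le f$. By the choice of $\alpha$ and $r$,
$$\sum_i|K_i|\ge n-|T|>c\,(4|T|+4g+f)\ge c\sum_i(m_i+f_i).$$
Fix $i$ such that $|K_i|>c(m_i+f_i)$.

Join each two consecutive terminals of $F_i$ by a path of length two along the boundary of the disk, forming a cycle $R$. The resulting plane graph is $2$-connected and simple, by $(\dagger)$ and since $H$ has no $2$-faces. To each of its non-triangular faces, including the outer one, add a new vertex adjacent to all vertices of the face, and call it a \emph{center}. We obtain a simple triangulation $Q$ of the sphere. Call a vertex of $Q$ \emph{special} if it belongs to $R$, or it is the center of a face incident with an edge of $R$, or it is the center or a vertex of a bounded $4$-face of $F_i$. The number of special vertices is at most
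$$3m_i+1+5f_i\le 5(m_i+f_i)<\lfloor\delta|V(Q)|\rfloor.$$
By Theorem~\ref{thm-linear}, $Q$ contains an induced D-reducible configuration or an obstructing cycle with no special vertices.

Consider first a configuration. The centers are pairwise non-adjacent, and those that are not special have degree at least five. Hence, the configuration contains a vertex of $K_i$. Its free completion occurs in the graph obtained from $H$ by adding the centers drawn in the disk of $F_i$, with their edges to $F_i$. By Lemma~\ref{lemma-sub} with $X$ being the set of these centers, $K_i$ contains a patch of $H$, a contradiction.

Next, consider an obstructing cycle $D$. It is drawn in the open disk of $F_i$. Suppose that only centers lie inside $D$. Each of them has at least four neighbors in $D$, and so by planarity there is only one. Then $D$ has length four and it is the boundary of a $4$-face of $F_i$, which is not possible since $D$ has no special vertices. Hence, a vertex of $K_i$ lies inside $D$. By $(\dagger)$, the cycle $D$ has five vertices, none of them is a center, and no chord of $D$ is drawn inside it. If a vertex of $K_i$ inside $D$ were adjacent to all vertices of $D$, then by $(\dagger)$ the five resulting triangles would be faces, and $D$ would not be obstructing. Thus, Lemma~\ref{lemma-five} applies to the part of $H$ drawn in the closed disk bounded by $D$. By Lemma~\ref{lemma-sub}, we again obtain a patch contained in $K_i$.
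\end{proof}

In order to use Lemma~\ref{lemma-find}, we need to add diagonals to the $4$-faces. This requires care, as a diagonal may create a $4$-cycle with vertices inside, which turns into a new $4$-face once they are deleted. We cannot add a diagonal to such a face, because Lemma~\ref{lemma-peel} needs all the diagonals to be drawn together with the whole graph. One of the two diagonals usually avoids this problem.

\begin{lemma}\label{lemma-diag}
Let $F$ be a simple plane graph in which no cycle of length at most four has a vertex inside. Let $h$ be a bounded $4$-face of $F$ whose vertices all have degree at least five. Then a diagonal can be added to $h$ so that the graph remains simple and no cycle of length at most four has a vertex inside.
\end{lemma}
\begin{proof}
Let $v_1v_2v_3v_4$ be the boundary of $h$. A \emph{shortcut} is a path of length at most three that joins two opposite vertices of $h$ and has no other vertex on $h$. Suppose that there exist shortcuts $P$ from $v_1$ to $v_3$ and $P'$ from $v_2$ to $v_4$. By planarity, they share an internal vertex $u$, and by symmetry we can assume that $v_1u\in E(P)$ and $v_2u\in E(P')$. Consider the triangle $v_1v_2u$ and the cycle $C$ formed by $uv_2v_3$ and the part of $P$ between $u$ and $v_3$. Both have length at most four. Thus $v_4$ is inside neither of them, and the same follows for $h$. Hence, $h$ and the insides of the two cycles cover all angles at $v_2$. At most one edge at $v_2$ is drawn inside $C$ and none inside the triangle, and so $v_2$ has degree at most four, a contradiction.

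We can therefore assume that there is no shortcut from $v_1$ to $v_3$, and add the diagonal $v_1v_3$. The graph remains simple, and every new cycle of length at most four passes through $v_2$ or $v_4$. Up to symmetry, it is either the facial triangle $v_1v_2v_3$ or a cycle $v_1v_2uv_3$. In the latter case, the inside of the triangle $v_2uv_3$ of $F$ is a face, and the cycle encloses just two triangular faces.
\end{proof}

Later, we will not be free to choose the diagonal given by Lemma~\ref{lemma-diag}. We use the lemma only to remove all pieces with four terminals, after which every choice of diagonals is acceptable. It is important that none of the added edges remains in the resulting graph.

\begin{lemma}\label{lemma-clean}
For every $g\ge 1$, there exists an integer $q_1=q_1(g)$ as follows. Let $G$ be a simple graph embedded in a surface of Euler genus $g$ and let $S\subseteq V(G)$. Then $G$ has an induced subgraph $G'$ such that
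\begin{enumerate}[(a)]
\item if a piece with at most four terminals occurs in $G'$ with a non-empty interior $K$, then $K\cap S\neq\emptyset$, and
\item if $X\subseteq V(G')$ and $G'-X$ is colorable, then $G-X-X'$ is colorable for some set $X'\subseteq V(G)\setminus S$ of size at most $q_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $r'=31r(g)$ and $q_1=(4+r')N(g)$. Suppose that a contractible cycle of length at most four is not contained in $S$ and has a vertex inside. By Lemmas~\ref{lemma-four} and~\ref{lemma-sub}, there is a patch inside the cycle. It is $(4,S)$-cheap, as shown by the vertices of the cycle not in $S$. Hence, $G$ $(4,S)$-reduces to a graph $G_1$ that has no such cycle.

Starting from $G_1$, we proceed in rounds. At the beginning of each round, the current graph is an induced subgraph of $G_1$. If it satisfies (a), then we call it $G'$ and stop. Otherwise, we choose a piece $F$ that violates (a) and omit its links. Since $G_1$ is simple, so is $F$, and each cycle of $F$ of length at most four corresponds to a contractible cycle of $G_1$ that is not contained in $S$. Thus, no such cycle has a vertex inside. We maintain these two properties of $F$, and apply the first applicable rule among the following, both to $F$ and to the current graph, until $F$ has no inner vertices.
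\begin{enumerate}
\item If an inner vertex has degree at most four, then delete it. Otherwise, if there are at most $r'$ inner vertices, then delete a component of the subgraph induced by them. By Lemmas~\ref{lemma-four} and~\ref{lemma-sub}, in both cases we delete an $(r',S)$-cheap patch.
\item If a bounded $4$-face of $F$ is incident with at most one terminal and all its vertices have degree at least five in $F$, then add the diagonal given by Lemma~\ref{lemma-diag}.
\item Otherwise, each bounded $4$-face of $F$ is incident with a terminal of degree at most four, or with two terminals. There are at most $16$ faces of the first kind. There are at most $6$ of the second kind, since three common neighbors of two terminals would give a $4$-cycle with a vertex inside. Let $H$ be the image of $F$ in the surface and let $B$ be the image of the set of terminals. Each of the at most four boundary arcs of the disk accounts for at most one further $4$-face of $H$, and so $H$ has at most $26$ of them. All cycles of $H-B$ are contractible, and no vertex of $B$ lies inside them. Since $|V(H)|>31r(g)$, Lemma~\ref{lemma-find} gives an $(r',S)$-cheap patch consisting of inner vertices. It is also a patch in the current graph, and we delete it.
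\end{enumerate}
Each added diagonal has an inner end. Hence, at the end of the round, we again have an induced subgraph of $G_1$.

No rule creates a new bounded $4$-face in $F$, since no $4$-cycle has a vertex inside. Thus, each diagonal is added to a $4$-face of the original piece $F$ that is incident with at most one terminal. No vertex of $G_1$ lies in this face, by the choice of $G_1$. No edge of $G_1$ lies in it either, as it would have an inner end and belong to $F$. Therefore, the diagonals from all the rounds are drawn in distinct faces of $G_1$. Let $G_2$ be the embedded graph obtained by adding all of them to $G_1$. A diagonal is not incident with the patches deleted before it was added, and so $G_2$ $(r',S)$-reduces to $G'$. We obtain (b) by applying Lemma~\ref{lemma-peel} first to $G_2$ and $G'$, and then to $G$ and $G_1$.
\end{proof}

\section{Small obstructions}\label{sec-small}

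An \emph{obstruction} is a non-colorable graph all of whose proper subgraphs are colorable. Our next goal is to add diagonals without creating a small obstruction. We first show that, whatever diagonals are chosen, small obstructions can only appear within one bounded set.

\begin{lemma}\label{lemma-sun}
For all integers $g,b\ge 1$, there exists an integer $w=w(g,b)$ as follows. Every simple graph $G$ embedded in a surface of Euler genus $g$ has a set $W$ of at most $w$ vertices such that, for every graph $G^*$ obtained from $G$ by adding at most one diagonal to each $4$-face, every obstruction in $G^*$ with at most $b$ vertices is a subgraph of $G^*[W]$.
\end{lemma}
\begin{proof}
Consider the family of vertex sets of all such obstructions, over all choices of $G^*$. It suffices to bound its size in terms of $g$ and $b$. If it is sufficiently large, then the sunflower lemma~\cite{er} gives as many obstructions $J_1,J_2,\ldots$ as we wish, and a set $Z$ properly contained in each $V(J_i)$, such that the sets $V(J_i)\setminus Z$ are pairwise disjoint. Let $P_i$ be a component of $J_i-Z$, and let $L_i$ consist of $P_i$ and the edges of $J_i$ from $P_i$ to $Z$, together with their ends. By passing to a subfamily, we can assume that $V(L_i)\cap Z$ is the same set $Z'$ for all $i$.

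The graphs $L_i$ may use different diagonals of the same face. However, each $L_i$ uses at most $b^2$ diagonals, and each diagonal belongs to at most one of these graphs. Hence, we can choose $n=4g+3$ of them that are drawn together without crossings. We have $|Z'|\le2$, as otherwise $K_{3,n}$ would embed in the surface.

We claim that some $L_i$ can be drawn as a piece with the set of terminals $Z'$. If $|Z'|\le1$, then by the additivity of Euler genus one of them is planar, which suffices. If $|Z'|=2$, then choose a path between the two vertices of $Z'$ in each $L_i$, and view these paths as $n$ parallel edges. They form at least $n-g$ faces that are open disks, and the total length of all faces is $2n$. Since the lengths are even, at least $n-2g$ of the faces are $2$-faces, and so at most $4g$ sides of the edges are not incident with $2$-faces. Thus, one of the paths has $2$-faces on both sides. The corresponding graph $L_i$ is drawn in the disk bounded by the two neighboring paths, which proves the claim.

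By Lemma~\ref{lemma-four}, a coloring of $J_i-V(P_i)$ extends to $J_i$. This is a contradiction.
\end{proof}

Given a coloring of $G[W]$, we can choose a diagonal compatible with it in every $4$-face that sees at least three colors. Lemma~\ref{lemma-many} enables us to ensure this for almost all of them.

\begin{lemma}\label{lemma-choose}
Let $G$ be a simple graph embedded in a surface of Euler genus $g\ge1$, such that every subgraph with at most $w(g,b)$ vertices is colorable. Then we can add a diagonal to all but at most $N(g)$ of the $4$-faces of $G$ so that every subgraph of the resulting graph with at most $b$ vertices is colorable.
\end{lemma}
\begin{proof}
Let $W$ be the set from Lemma~\ref{lemma-sun}, and let $\mathcal F$ be the set of $4$-faces of $G$ with all vertices in $W$. To \emph{fill} a face $v_1v_2v_3v_4$ means to draw a new triangle $u_1u_2u_3$ in it and to join $u_i$ to $v_i$ and $v_{i+1}$ for $i=1,2,3$. The new vertices form a patch by Lemma~\ref{lemma-four}. In every coloring, a filled face sees at least three colors, as otherwise only two colors would be available for the triangle.

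The graph $G[W]$ is colorable. Let $\mathcal F'\subseteq\mathcal F$ be a maximal set such that $G[W]$ with the faces of $\mathcal F'$ filled has a coloring $\varphi$. By Lemma~\ref{lemma-many}, we have $|\mathcal F\setminus\mathcal F'|<N(g)$. To each face of $\mathcal F'$, add a diagonal whose ends have different colors in $\varphi$. To each $4$-face of $G$ not in $\mathcal F$, add a diagonal with an end not in $W$. If $G^*$ is the resulting graph, then $\varphi$ gives a coloring of $G^*[W]$. By the choice of $W$, the graph $G^*$ contains no obstruction with at most $b$ vertices.
\end{proof}

We now have everything needed for the local-to-global theorem.

\begin{proof}[Proof of Theorem~\ref{thm-main}]
We use induction on $g$. For $g=0$, we can take $X=\emptyset$ by the Four Color Theorem. For $g\ge1$, let $r=r(g)$, $N=N(g)$ and $b=r(2s+N+1)$, and set
\begin{align*}
q(g)&=q_1(g)+\max\bigl(rN,\;r+2q(g-1)\bigr),\\
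t(g,s)&=\max\bigl(w(g,b),\;t(g-1,s)\bigr).
\end{align*}
We can assume that the surface has Euler genus exactly $g$. Let $G'$ be the subgraph given by Lemma~\ref{lemma-clean}. It suffices to find a set $X\subseteq V(G')\setminus S$ of size at most $q(g)-q_1(g)$ such that $G'-X$ is colorable. Let $G^*$ be obtained from $G'$ by adding diagonals according to Lemma~\ref{lemma-choose}.

Suppose first that $G^*-S$ has a non-contractible cycle $C$ of length at most $r$. By cutting the surface along $C$ and patching the holes, we see that $G'-V(C)$ is a disjoint union of at most two graphs embedded in surfaces of smaller Euler genus. They are subgraphs of $G$, and so the induction hypothesis applies to them. We let $X$ be the union of $V(C)$ with the resulting sets.

Hence, we can assume that there is no such cycle. Starting from $G^*$, delete $(r,S)$-cheap patches as long as possible, and let $H$ be the resulting induced subgraph. Consider a $4$-face of $H$. If it contains no vertex of $G'$, then it is a $4$-face of $G^*$, and there are at most $N$ of those. Otherwise, the vertices of $G'$ in it form the interior of an occurrence in $G'$ of a piece with four terminals. By Lemma~\ref{lemma-clean}(a), one of them belongs to $S$. Thus, the number of $4$-faces of $H$ is at most $N+s$.

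Since $H$ has no $(r,S)$-cheap patch, Lemma~\ref{lemma-find} with $B=S\cap V(H)$ shows that $|V(H)|\le r(2s+N+1)=b$. By the choice of $G^*$, the graph $H$ is colorable. By Lemma~\ref{lemma-peel}, there exists a set $X\subseteq V(G')\setminus S$ of size at most $rN$ such that $G^*-X$, and thus also $G'-X$, is colorable.
\end{proof}

\section{Linear-time decision algorithm}\label{sec-alg}

Since $q$ does not depend on $s$, Theorem~\ref{thm-main} gives a perturbation many independent chances to make the graph colorable.

\begin{lemma}\label{lemma-chance}
Let $g,k,m\ge0$ be integers and let $q=q(g)$. Let $G$ be a graph of Euler genus at most $g$ in which every subgraph with at most $t(g,k+mq)$ vertices is colorable, and let $P$ be a set of at most $k$ vertices of $G$. If each vertex not in $P$ is deleted independently with probability at least $p$, then the resulting graph is colorable with probability at least $1-(1-p^q)^m$.
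\end{lemma}
\begin{proof}
For $i=1,\ldots,m$, let $X_i$ be the set given by Theorem~\ref{thm-main} for $S=P\cup X_1\cup\ldots\cup X_{i-1}$. These sets are pairwise disjoint and disjoint from $P$. Each is deleted entirely with probability at least $p^q$, independently of the others, and if this happens for one of them, then the resulting graph is colorable.
\end{proof}

Theorem~\ref{thm-robust} follows by taking $k=0$ and $m$ such that $(1-p^q)^m<\varepsilon$. For the algorithm, we also need to consider graphs whose small obstructions are destroyed by the perturbation. We use the standard device of deleting the vertices in two stages.

\begin{proof}[Proof of Theorem~\ref{thm-alg}]
For an input $(G,\psi)$, let $G^\psi$ be obtained from $G$ by adding a clique on new vertices $c_1,\ldots,c_4$ and joining each precolored vertex $v$ to the three vertices $c_i$ with $i\neq\psi(v)$. Then $\psi$ extends to a coloring of $G$ if and only if $G^\psi$ is colorable. Using one handle for each edge between $G$ and the clique, we see that the Euler genus of $G^\psi$ is at most $g$, where $g$ is the Euler genus of $\Sigma$ plus $6k$. Let $q=q(g)$ and $\sigma=\varepsilon\rho/2$, choose $m$ so that $(1-\sigma^q)^m\le\varepsilon/2$, and let $t=t(g,k+4+mq)$.

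The algorithm tests whether $G^\psi$ contains one of the finitely many obstructions with at most $t$ vertices. This takes linear time by~\cite{eppstein}. If it finds one, then it returns its intersection with $G$, which has no coloring agreeing with $\psi$. Otherwise, it reports that $\psi$ extends.

Fix an input $(G,\psi)$. Let $a(p)$ be the probability that $(G_p)^\psi$ contains no obstruction with at most $t$ vertices, and let $b(p)\le a(p)$ be the probability that it is colorable. The algorithm errs on $G_p$ with probability $a(p)-b(p)$. For $p\le\rho-\sigma$, we can generate $G_{p+\sigma}$ from $G_p$ by deleting each remaining vertex that is not precolored with probability $\sigma/(1-p)\ge\sigma$. Apply Lemma~\ref{lemma-chance} to $(G_p)^\psi$, with $P$ consisting of the clique and the precolored vertices. This gives $b(p+\sigma)\ge a(p)-\varepsilon/2$, and thus
$$\int_0^\rho a(p)\,dp\le\sigma+\int_0^{\rho-\sigma}\Bigl(b(p+\sigma)+\frac\varepsilon2\Bigr)\,dp\le\varepsilon\rho+\int_0^\rho b(p)\,dp.$$
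Consequently, the probability $\frac1\rho\int_0^\rho(a(p)-b(p))\,dp$ that the algorithm errs on a $\rho$-perturbation is at most $\varepsilon$.
\end{proof}

\end{document}
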